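\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\ii}{{\rm i}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Hearing the Shape of a Random Convex Drum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kac's problem for strictly convex plane domains whose support function is a Gaussian field of Mat\'ern type with an arbitrary smooth mean. We prove that, with probability one, the Dirichlet spectrum of a single sample determines it up to isometry. More precisely, the spectrum is injective on an explicit class of domains which has full measure for every such field of sufficiently high finite smoothness. No symmetry, analyticity or closeness to an ellipse is assumed, and the eigenvalues need only be known up to polynomially small errors. The proof uses the wave trace away from the lengths of periodic orbits. It combines a Born approximation for the boundary roughness, correlations averaged over frequency bands, and the asymptotics of billiard loops near the boundary.
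\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Kac \cite{Kac} asked whether a bounded plane domain is determined up to isometry by the eigenvalues $k_1^2\le k_2^2\le\cdots$ of its Dirichlet Laplacian. The answer is negative for nonconvex polygons \cite{GWW}, and the question remains open for domains with smooth boundary (cf.\ \cite{CK}). It is natural to ask whether at least a typical domain can be heard.

The known uniqueness theorems for curved domains concern special classes. Zelditch \cite{Z} proved that the spectrum is injective on a generic class of analytic domains with a reflection symmetry, and central symmetry is treated in \cite{HZ23}. There are results for certain extremal ovals \cite{MM,Wa}, for ellipses of small eccentricity \cite{HZ22}, and, locally, for almost every ellipse \cite{Ko}. Nearly circular domains with an axis of symmetry are rigid under symmetric deformations \cite{DKW,HZ22}. For general smooth domains one has compactness of isospectral sets \cite{OPS}, and Zhou \cite{Zh} recently showed that analyticity is audible among smooth strictly convex domains. We are not aware of a published uniqueness theorem for a class that is dense, or has positive measure, among all strictly convex domains.

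In this paper we solve the almost sure version of the problem for convex domains of finite smoothness. The formulation is modeled on a conjecture of Berestycki and Wong \cite{BW} for Liouville quantum gravity: a random geometry should be a measurable function of its own spectrum.

Let $\T=\R/2\pi\mathbb Z$ and $e(\theta)=(\cos\theta,\sin\theta)$. A function $p$ on $\T$ with $\rho:=p+p''>0$ is the support function of a strictly convex domain $\Omega$. The boundary point with outer normal $e(\theta)$ is $x(\theta)=pe+p'e'$, the radius of curvature is $\rho$, and the perimeter is $\ell=\int p\,d\theta=\int\rho\,d\theta$.

\begin{assumption}\label{as}
Let $p_0\in C^\infty(\T)$ be real, $\tau>0$ and $m\ge500$. The support function is
\[
p(\theta)=p_0(\theta)+\tau\sum_{n\in\mathbb Z}(1+n^2)^{-m/4}\,\mathfrak g_ne^{\ii n\theta},\qquad \mathfrak g_{-n}=\overline{\mathfrak g_n},
\]
where the $\mathfrak g_n$, $n\ge0$, are independent standard Gaussians, real for $n=0$ and complex otherwise. We condition on the event $\rho>0$, which has positive probability.
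\end{assumption}

The covariance operator of $p$ has principal symbol proportional to $\tau^2|\xi|^{-m}$, and the samples lie in $C^s$ for all $s<\mu:=(m-1)/2$. Our main result is the following.

\begin{theorem}\label{main}
The classes $\G_{m,\tau}$ of strictly convex domains given in Definition \ref{def:G} have the following properties.
\begin{itemize}
\item[(i)] Under Assumption \ref{as}, $\Omega\in\G_{m,\tau}$ almost surely, whatever $p_0$ is.
\item[(ii)] Let $\Omega\in\G_{m,\tau}$ and $\tilde\Omega\in\G_{\tilde m,\tilde\tau}$ with $500\le m\le\tilde m$. If $k_j(\Omega)-k_j(\tilde\Omega)=O(j^{-m})$, then $\Omega$ and $\tilde\Omega$ are isometric.
\end{itemize}
In particular, the isometry class of the random domain is almost surely a measurable function of its Dirichlet spectrum.
\end{theorem}

No knowledge of $p_0$, $m$ or $\tau$ is needed. The union $\G$ of the classes is $C^s$-dense among strictly convex domains for every $s$. As in \cite{Z}, uniqueness holds within the class: we do not exclude an isospectral domain outside $\G$. The bound $500$ has not been optimized.

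We now outline the proof. For a smooth domain, the wave trace $\sum_je^{-\ii tk_j}$ is smooth away from the lengths of periodic orbits \cite{AM}. A rough boundary point also diffracts waves, so every billiard loop based at that point contributes a small term. In Theorem \ref{born} we prove that these terms are, to leading order, linear in the high frequency part of $p$. Loops with a common base point carry the same noise. Their contributions are therefore correlated, and Proposition \ref{corr} detects this in a single sample by averaging over frequency. The correlations give the amplitudes of the loops that travel once around the boundary in $q$ links. As $q\to\infty$, the leading term of the amplitude yields the parameter $\theta$, and the next term yields the function
\begin{equation}\label{beta}
\beta=-\tfrac16(\partial_\theta^2+1)\rho^{-2/3}
\end{equation}
up to a constant. Together with $\ell$, this determines $\rho$.

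Several techniques are borrowed. Frequency averaging of a Born term for one realization of a Gaussian field was introduced in inverse scattering by Lassas, P\"aiv\"arinta and Saksman \cite{LPS}, and developed in \cite{CHL,LLW}. The loop functions come from \cite{MM}, and their analysis follows Lazutkin \cite{La}. We also use the multiple reflection expansion \cite{BB,HaZ}, Hadamard variation of the wave trace \cite{HZ12}, frequency dependent smoothing \cite{Iv}, and positive commutators near glancing rays \cite{MS}.

Section \ref{s2} treats billiard loops. Section \ref{s3} defines $\G_{m,\tau}$ and proves part (i). The Born approximation is derived in Section \ref{s4}, the inverse problem is solved in Section \ref{s5}, and Section \ref{s6} lists remaining questions. The microlocal estimates are proved in two appendices. We write $\hat\chi(\lambda)=\int\chi(t)e^{-\ii t\lambda}dt$, and $\vartheta\in C_0^\infty(-1,1)$ is a fixed even cutoff equal to $1$ on $[-\frac12,\frac12]$.

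\section{Billiard loops}\label{s2}

In this section $p\in C^{200}$ and $\rho>0$. A \emph{loop} $\gamma$ based at $\theta$ is a billiard path which starts and ends at $x(\theta)$. Let it have $n\ge2$ links of lengths $l_0,\dots,l_{n-1}$, and let $\varphi_0,\dots,\varphi_n\in(0,\pi)$ be its angles with the positively oriented tangent at the successive vertices. It is \emph{periodic} if $\varphi_n=\varphi_0$.

In arc length coordinates, loops are the critical points in $s_1,\dots,s_{n-1}$ of
\[
\Phi(s_0,\dots,s_n)=\sum_{i<n}|x(s_i)-x(s_{i+1})|,\qquad s_n=s_0 .
\]
The Hessian $\mathcal H$ is tridiagonal, with
\begin{equation}\label{hess}
\mathcal H_{ii}=\sin^2\varphi_i\Big(\frac1{l_{i-1}}+\frac1{l_i}\Big)-\frac{2\sin\varphi_i}{\rho(\theta_i)},\qquad
\mathcal H_{i,i+1}=\frac{\sin\varphi_i\sin\varphi_{i+1}}{l_i}.
\end{equation}
The loop is \emph{nondegenerate} if $\det\mathcal H\ne0$, or equivalently if the endpoint $\theta_n(\theta,\varphi_0)$ satisfies $\partial\theta_n/\partial\varphi_0\ne0$. It then lies on a branch of loops parametrized by the base point. Its length $L_\gamma(\theta)$ satisfies $L_\gamma'=\rho(\cos\varphi_n-\cos\varphi_0)$, which vanishes exactly at periodic loops. We set $c_\gamma=e^{\ii\pi(3n+\operatorname{sgn}\mathcal H)/4}$ and
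\begin{equation}\label{amp}
a_\gamma=\frac{\rho(\theta)\prod_{i=0}^n\sin\varphi_i}{|l_0\cdots l_{n-1}\det\mathcal H|^{1/2}}
=\left(\frac{\rho(\theta)\sin^2\varphi_0\sin\varphi_n}{|\partial\theta_n/\partial\varphi_0|}\right)^{1/2}.
\end{equation}
The two expressions agree by Cramer's rule for the linearized reflection equations. Reversing $\gamma$ does not change $L_\gamma$, $a_\gamma$ or $c_\gamma$.

\begin{lemma}\label{loops}
Let $I=\int\rho^{1/3}d\theta$. There is $q_0\ge3$ such that the following hold for $q\ge q_0$.
\begin{itemize}
\item[(i)] Each $\theta$ is the base of exactly one loop $\gamma_q(\theta)$ with $q$ links that winds once counterclockwise, and this loop is nondegenerate. Up to reversal, every loop with $q$ links and length at most $3\ell/2$ is of this form.
\item[(ii)] Its length is $L_q(\theta)=\ell-I^3/(24q^2)+O(q^{-4})$, and the functions $L_q$ have pairwise disjoint ranges.
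\item[(iii)] Its amplitude is $a_q(\theta)=A_q\big(1+y_q^2\beta(\theta)+O(q^{-4})\big)$. Here $A_q$ and $y_q$ do not depend on $\theta$, $y_q=I/(2q)+O(q^{-2})$, and $q^2A_q$ is a $C^2$ function of $1/q$ with value $I^{3/2}/4$ at $0$.
\item[(iv)] If $\theta\ne\theta'$ and $\gamma_q(\theta)$, $\gamma_q(\theta')$ share a link, then both are periodic.
\end{itemize}
\end{lemma}

\begin{proof}
We first construct an almost conserved quantity. Consider a link from $(\theta,\varphi)$ to $(\theta_1,\varphi_1)$ with $\varphi$ small, and put $\phi=\theta+\varphi=\theta_1-\varphi_1$. Define $z(v)=v+O(v^2)$ by
\[
\tfrac12\rho(\phi)z^2=\int_0^v\rho(\phi+v')\sin v'\,dv'.
\]
The link is orthogonal to $e(\phi)$, so $z(\varphi_1)=-z(-\varphi)$. With $r_i=\rho^{(i)}/\rho$,
\[
z^2=v^2\Big(1+\frac{2r_1}3v+\Big(\frac{r_2}4-\frac1{12}\Big)v^2+\frac{r_3-r_1}{15}v^3+O(v^4)\Big).
\]
Let $Y(\theta,\varphi)=\rho(\theta)^{1/3}\varphi(1+B(\theta)\varphi^2)$. In the expansion of $\log(Y(\phi+v,v)/z)$ in powers of $z$, the coefficient of $z$ is zero and that of $z^3$ is
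\[
B'-\frac23r_1B+\frac{r_3}{45}-\frac{r_1r_2}9+\frac{8r_1^3}{81}-\frac{r_1}{45}.
\]
This vanishes for $B=-r_2/45+r_1^2/27-1/30$. With this choice the first odd term is $O(z^5)$. Since $Y$ is odd in $\varphi$, one reflection gives
\begin{equation}\label{Y}
Y_1=Y+O(Y^6).
\end{equation}

In the coordinates $(\theta,Y)$, the invariant area form $\rho\sin\varphi\,d\theta\wedge d\varphi$ has density $w=\rho\sin\varphi\,\partial_Y\varphi=\rho^{1/3}Y(1+O(Y^2))$. Put
\[
W(Y)=\int_0^{2\pi}w\,d\theta,\qquad X(\theta,Y)=\frac1{W(Y)}\int_0^\theta w\,d\theta .
\]
The area form becomes $W(Y)\,dX\wedge dY$, and $X_Y=O(Y)$. Area preservation and \eqref{Y} give $\partial X_1/\partial X=1+O(Y^5)$. Hence
\[
X_1=X+f(Y)+O(Y^5),\qquad f(Y)=2Y/I+O(Y^2).
\]
Both remainders may be differentiated, with the loss of one power of $Y$ for a $Y$-derivative.

Let $Y\le C/q$ and $1\le j\le q$. Then $Y_j=Y+O(q^{-5})$ and $X_j=X+jf(Y)+O(q^{-4})$. In the variables $(X,qY)$, the differential of each step is the shear with entry $f'(Y)/q$, up to $O(q^{-5})$. Multiplying $j$ such matrices, we obtain at fixed $\theta$
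\begin{equation}\label{twist}
X_\theta(\theta_j,Y_j)\frac{\partial\theta_j}{\partial Y}=jf'(Y)+X_Y(\theta,Y)-X_Y(\theta_j,Y_j)+O(q^{-3})>0 .
\end{equation}

A $q$-link path which winds once counterclockwise has an angle $O(1/q)$. By \eqref{Y}, all its angles are $O(1/q)$. Thus \eqref{twist} gives existence, uniqueness and nondegeneracy of $\gamma_q(\theta)$. A $q$-link loop of length at most $3\ell/2$ has a link of length $O(1/q)$, so up to reversal its angles are also $O(1/q)$. Each link is then $1-O(q^{-2})$ times its arc, and the loop winds once. This proves (i).

Let $f(y_q)=1/q$. On $\gamma_q(\theta)$ we have $Y=y_q(1+O(q^{-4}))$. The integral $I_i$ of $\rho^{1/3}d\theta$ over the $i$th arc is $I/q+O(q^{-2})$, and $\sum I_i=I$. Expansion about the midpoint shows that the arc exceeds its chord by $I_i^3/24+O(q^{-5})$. Summation proves (ii).

For $j=q$, the two terms $X_Y$ in \eqref{twist} cancel up to $O(q^{-5})$. Since $X_\theta=w/W$, formula \eqref{amp} gives
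\[
a_q=(qf'W)^{-1/2}\rho\sin^2\varphi\,\partial_Y\varphi\,\big(1+O(q^{-4})\big),\qquad Y=y_q .
\]
Moreover,
\[
\rho\sin^2\varphi\,\partial_Y\varphi=Y^2\Big(1-\big(5B+\tfrac13\big)\rho^{-2/3}Y^2+O(Y^4)\Big),
\]
and $-(5B+\frac13)\rho^{-2/3}=\rho^{-2/3}(r_2/9-5r_1^2/27-1/6)=\beta$. This is (iii), with $A_q=y_q^2(qf'(y_q)W(y_q))^{-1/2}$.

In (iv), both loops lie on one lifted trajectory $(\theta_i)$, with $\theta_q=\theta_0+2\pi$ and $\theta_{j+q}=\theta_j+2\pi$ for some $0<j<q$. The paths $(\theta_i)_{i=0}^j$ and $(\theta_{q+i}-2\pi)_{i=0}^j$ have the same endpoints. They coincide by \eqref{twist}, so the trajectory is periodic.
\end{proof}

Call $t\in(0,\ell)$ \emph{regular} if every loop of length $t$ is nondegenerate and not periodic. By Lemma \ref{loops}, the loops with lengths in a compact subset of $(0,\ell)$ have a bounded number of links and form a compact set. Hence the regular values form an open set, and each is the length of finitely many loops.

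\section{Gaussian random domains}\label{s3}

Fix a real even Schwartz function $g$ with $\hat g\in C_0^\infty(-1,1)$ and $\int\hat g^2=1$. For $\xi\ne0$, define
\begin{equation}\label{Z}
Z(\theta,\xi,k)=k^{\frac m2+\frac13}\int_\R g(\xi k^{2/3}y)e^{\ii\xi ky}p(\theta+y)\,dy .
\end{equation}
We denote frequency averages by
\[
\langle F\rangle=\lim_{\mathbb N\ni\Lambda\to\infty}\frac1\Lambda\int_\Lambda^{2\Lambda}F(k)\,dk .
\]
Finally, let $\mathcal J=(\beta',\beta'',\beta''')$ and $D_c=\operatorname{diag}(c,c^2,c^3)$.

\begin{definition}\label{def:G}
The class $\G_{m,\tau}$ consists of the domains with $\rho>0$ that satisfy the following conditions.
\begin{itemize}
\item[(G1)] $p\in C^s(\T)$ for all $s<\mu$.
\item[(G2)] For all $\theta_1,\theta_2$ and all $\xi_1,\xi_2\ne0$, the average $\langle Z(\theta_1,\xi_1,\cdot)\overline{Z(\theta_2,\xi_2,\cdot)}\rangle$ equals $\tau^2|\xi_1|^{-m-1}$ if $(\theta_1,\xi_1)=(\theta_2,\xi_2)$, and equals $0$ otherwise.
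\item[(G3)] No loop of length $\ell$ is periodic or degenerate.
\item[(G4)] There is a set $\Theta\subset\T$ of full measure such that, for $\theta\in\Theta$, $q\ge q_0$ and $r>3q$, the loop $\gamma_q(\theta)$ is not periodic, and any two loops with a common base point and lengths $L_q(\theta)$, $L_r(\theta)$ are $\gamma_q(\theta)$, $\gamma_r(\theta)$ up to reversal.
\item[(G5)] $\mathcal J$ is injective, $(\beta'',\beta''')$ never vanishes, and $\mathcal J(\T)\cap D_{-1}\mathcal J(\T)=\emptyset$.
\end{itemize}
\end{definition}

We record a consequence of (G3). The loops with fewer than $q_0$ links and length in $[\ell/2,\ell]$ form a compact set, so those with length near $\ell$ are nondegenerate and not periodic. The critical values of each $L_q$ form a null set. Hence there is $t_*<\ell$ such that
\begin{equation}\label{window}
\begin{gathered}
\text{all loops with length in $(t_*,\ell]$ are nondegenerate,}\\
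\text{and almost every $t\in(t_*,\ell)$ is regular.}
\end{gathered}
\end{equation}

Conditions (G3)--(G5) will follow from a dimension count.

\begin{lemma}\label{thin}
For a tuple $\boldsymbol\theta\in\T^d$ of distinct angles, let $j(\boldsymbol\theta,p)\in\R^N$ be a fixed selection of the numbers $\ell$ and $p^{(i)}(\theta_l)$, $i\le7$. Let $\mathcal B\subset\T^d\times\R^N$ be covered by countably many $C^1$ images of open subsets of $\R^{N-1}$. Then almost surely no $\boldsymbol\theta$ satisfies $(\boldsymbol\theta,j(\boldsymbol\theta,p))\in\mathcal B$.
\end{lemma}

\begin{proof}
The $N$ functionals are linearly independent. Near a given tuple there are therefore trigonometric polynomials $f_1,\dots,f_N$ for which $w\mapsto j(\boldsymbol\theta,p+\sum w_if_i)$ is an affine bijection of $\R^N$. Its inverse is $C^1$ in $(\boldsymbol\theta,j)$. So, for each $p\in C^8$, the exceptional $w$ lie in a $C^1$ image of $\mathcal B$, which is a null set. Any finite set of Fourier coefficients of $p$ has a density and is independent of the others. Fubini's theorem and a countable covering finish the proof.
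\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We may ignore the conditioning. Property (G1) follows from Sobolev embedding, since $p\in W^{s,P}$ almost surely for $s<\mu$ and $P<\infty$.

\emph{Proof of} (G2). The mean $p_0$ contributes $O(k^{-\infty})$ to $Z$, so we take $p_0=0$. Then
\[
Z=\frac{\tau k^{\frac m2-\frac13}}{|\xi|}\sum_n(1+n^2)^{-m/4}\mathfrak g_ne^{\ii n\theta}\,\hat g\Big(\frac{n+\xi k}{\xi k^{2/3}}\Big).
\]
Write $Z_i=Z(\theta_i,\xi_i,k)$. If $\xi_1\ne\xi_2$, then $\mathbb EZ_1\overline{Z_2}=0$ for large $k$, because the frequency supports are disjoint. If $\xi_1=\xi_2$ and $\theta_1\ne\theta_2$, it tends to $0$ by summation by parts. In the remaining case it is a Riemann sum converging to $\tau^2|\xi_1|^{-m-1}$.

Let
\[
X_\Lambda=\frac1\Lambda\int_\Lambda^{2\Lambda}\big(Z_1\overline{Z_2}-\mathbb EZ_1\overline{Z_2}\big)dk,
\]
with the four parameters in a compact box on which $\xi_1\xi_2\ne0$. The covariances of $Z_i(k)$ with $Z_l(k')$ and with its conjugate are bounded. They vanish unless $\big||\xi_i|k-|\xi_l|k'\big|\lesssim\Lambda^{2/3}$. Wick's formula gives $\mathbb E|X_\Lambda|^2\lesssim\Lambda^{-1/3}$. A derivative in the parameters costs at most a factor $\Lambda$. All moments in the second Gaussian chaos are comparable \cite[Theorem 5.10]{J}. The Gagliardo--Nirenberg inequality on the box thus yields
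\[
\mathbb E\sup|X_\Lambda|^{40}\lesssim\mathbb E\big(\|X_\Lambda\|_{L^{40}}^{36}\|X_\Lambda\|_{W^{1,40}}^4\big)\lesssim\Lambda^{-2}.
\]
This is summable in $\Lambda$, and (G2) follows simultaneously for all parameters.

\emph{Proof of} (G3). Fix one of the countably many combinatorial types of loops, and let $d$ be the number of distinct vertices. Given their angles, the values of $p,p',p''$ there are equivalent to the positions $x_l\in\R^2$ and the radii $\rho_l$. Together with $\ell$ this makes $N=3d+1$.

At a reflection point, the normal bisects two links, so its angle is an analytic function of the positions. If the loop has length $\ell$, then $\ell$ is also such a function. A periodic loop of length $\ell$ is thus described by the $3d$ parameters $(x_l,\rho_l)$. A general loop has one more parameter, the angle at its base. Degeneracy removes one parameter: by \eqref{hess}, $\det\mathcal H$ is a polynomial in the $1/\rho_l$ with a nonzero term of top degree. Lemma \ref{thin} applies in both cases.

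\emph{Proof of} (G4). By Fubini's theorem it suffices to treat a fixed $\theta$. We use $p,p'$ at the $d$ distinct vertices involved, so that $N=2d$. If $\gamma_q(\theta)$ is periodic, all angles are functions of the positions, and prescribing the angle $\theta$ is a nontrivial analytic equation. This leaves $2d-1$ parameters, so the event has probability zero.

Now let $\gamma,\gamma'$ be based at $\theta'$, with lengths $L_q(\theta),L_r(\theta)$. Put
\[
E_1=|\gamma_q(\theta)|-|\gamma|,\qquad E_2=|\gamma_r(\theta)|-|\gamma'|,
\]
where $|\cdot|$ denotes length. As functions of the positions, these are integer combinations of distances. A function $z\mapsto c+\sum c_i|z-x_i|$ with distinct $x_i$ and $(c_i)\ne0$ is analytic and nonconstant off the $x_i$. So whenever some link does not cancel, the equation $E_i=0$ confines the positions to countably many hypersurfaces.

By Lemma \ref{loops}, $\gamma$ either has fewer than $q_0$ links or is $\gamma_q(\theta')$ up to reversal. The same holds for $\gamma'$ with $r$ in place of $q$. If $\theta'=\theta$ and the conclusion of (G4) fails, then $E_1$ or $E_2$ is nontrivial, and $2d-1$ parameters remain.

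If $\theta'\ne\theta$, there is the extra parameter $\theta'$. By Lemma \ref{loops}(iv), $E_1$ is nontrivial, and at least $r-q>2q$ links of $\gamma_r(\theta)$ are not links of $\gamma'$. The loops $\gamma_q(\theta)$ and $\gamma$ together have at most $2q$ vertices. Hence one of these links has an endpoint $z$ lying on neither of them. Then $E_1$ is independent of $z$, while $E_2$ is nonconstant in $z$ for all positions of the other vertices. Again $2d-1$ parameters remain, and Lemma \ref{thin} applies.

\emph{Proof of} (G5). The derivative $\beta^{(i)}$ equals $\frac19\rho^{-5/3}p^{(i+4)}$ plus a function of lower derivatives of $p$. For $\theta_1\ne\theta_2$, the three equations $\mathcal J(\theta_1)=D_{\pm1}\mathcal J(\theta_2)$ can therefore be solved for $p^{(5)},p^{(6)},p^{(7)}$ at $\theta_1$. This leaves $2+16-3=15$ parameters, with $N=16$. Likewise, each of the systems $\beta'=\beta'''=0$ and $\beta''=\beta'''=0$ at one point leaves $7$ parameters, with $N=8$. Lemma \ref{thin} excludes all of them.
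\end{proof}

\section{The Born approximation}\label{s4}

Throughout this section $p$ satisfies (G1), and $\chi\in C_0^\infty(0,\ell)$ is supported in the set of regular values. For $0<\delta<1$, let $\Omega_k$ be the smooth domain with support function $p_k=\vartheta(k^{-\delta}D_\theta)p$. It has perimeter $\ell$, and
\begin{equation}\label{adm}
p_k\to p\ \text{ in }C^{20},\qquad\|p_k\|_{C^{20+j}}\le C_jk^{\delta j}.
\end{equation}
Let $e_j$ be real orthonormal eigenfunctions of $\Omega_k$, with frequencies $k_j$, and let $\psi_j=\partial_\nu e_j$. For $k'\in[k/2,2k]$, define the boundary function
\[
K_\chi=\sum_j\hat\chi(k_j-k')\frac{\psi_j^2}{2k_j}.
\]
The next result is proved in Appendices \ref{appA} and \ref{appB}. The point is that its estimates are uniform along the family $\Omega_k$.

\begin{proposition}\label{kernel}
The following hold uniformly in $k'\in[k/2,2k]$.
\begin{itemize}
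\item[(i)] For every $\delta<1$, $\int_{\partial\Omega_k}p_kK_\chi\,ds=O(k^{-\infty})$.
\item[(ii)] For $\delta=1/20$, uniformly in $\theta$,
\[
(p_k+p_k'')K_\chi=\sqrt{2/\pi}\,k'^{3/2}\sum_\gamma c_\gamma a_\gamma\chi(L_\gamma)e^{\ii k'L_\gamma}+O(k^{5/8}),
\]
where the sum is over the loops of $\Omega_k$ based at $\theta$.
\end{itemize}
\end{proposition}

For a support function $\mathfrak p$ near $p$, put $F_\chi(\mathfrak p)=\sum_j\hat\chi(k_j(\mathfrak p)-k')$.

\begin{lemma}\label{second}
On a $C^2$ neighborhood of $p$, the function $F_\chi$ is twice differentiable and
\[
|d^2F_\chi[v_1,v_2]|\lesssim k^9\|v_1\|_{C^2}\|v_2\|_{C^2}.
\]
\end{lemma}

\begin{proof}
Translate so that $p>0$. Pull back to the unit disk by the bi-Lipschitz map $ye(\theta)\mapsto yx_{\mathfrak p}(\theta)$. The coefficients of the Dirichlet form and the Jacobian are analytic functions of $\mathfrak p\in C^2$ with values in $L^\infty$. The inverse square root of the Laplacian of the disk lies in the Schatten class $S_4$. Hence the inverse Laplacian of the domain is unitarily equivalent to a self-adjoint Hilbert--Schmidt operator $B_{\mathfrak p}$ that is analytic in $\mathfrak p$.

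We have $F_\chi=\operatorname{Tr}f(B_{\mathfrak p})$. Here $f(b)=\hat\chi(b^{-1/2}-k')$ for $b>0$, $f=0$ for $b\le0$, and $f$ is cut off smoothly above the spectrum. Then $\|f\|_{H^3}\lesssim k^9$. Since $f(0)=f'(0)=0$,
\[
f(B)=\frac1{2\pi}\int\hat f(t)\big(e^{\ii tB}-1-\ii tB\big)dt .
\]
By Duhamel's formula, the second derivative of the bracket has trace norm $O(t^2)\|v_1\|_{C^2}\|v_2\|_{C^2}$. Finally, $\int t^2|\hat f|\,dt\lesssim\|f\|_{H^3}$.
\end{proof}

\begin{theorem}\label{born}
Let $\delta=1-1/(100\mu)$ and $p_k^\sharp=p-p_k$. Uniformly in $k'\in[k/2,2k]$,
\[
F_\chi(p)=\ii\sqrt{2/\pi}\,k'^{3/2}\int_\T\sum_\gamma c_\gamma a_\gamma L_\gamma\chi(L_\gamma)e^{\ii k'L_\gamma}\,p^\sharp_k\,d\theta+O\big(k^{\frac58+\frac1{50}-\mu}\big),
\]
where the sum is over the loops of $\Omega$ based at $\theta$.
\end{theorem}

\begin{proof}
Let $p_k^\flat=\vartheta(k^{-1/20}D_\theta)p$. By (G1) and $\mu>249$,
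\begin{equation}\label{sizes}
\|p_k^\sharp\|_{C^0}\lesssim k^{\frac1{50}-\mu},\qquad\|p_k^\sharp\|_{C^2}\lesssim k^{3-\mu},\qquad\|p-p_k^\flat\|_{C^4}\lesssim k^{-12}.
\end{equation}
Two applications of Lemma \ref{second} give
\[
F_\chi(p)=F_\chi(p_k)+dF_\chi(p_k^\flat)[p_k^\sharp]+O(k^{-\mu}).
\]

Rellich's identity $2k_j^2=\int p_k\psi_j^2ds$ and Proposition \ref{kernel}(i) show that
\[
k'F_\chi(p_k)+F_{-\ii\chi'}(p_k)=\sum_jk_j\hat\chi(k_j-k')=O(k^{-\infty}).
\]
The same holds for every derivative of $\chi$. Iterating from the bound $O(k^2)$, we get $F_\chi(p_k)=O(k^{-\infty})$.

A variation $v$ of the support function moves the boundary with normal velocity $v$. Hadamard's formula $dk_j[v]=-(2k_j)^{-1}\int v\psi_j^2ds$, summed over each eigenspace, gives $dF_\chi[v]=\ii\int vK_{t\chi}\,ds$. We apply Proposition \ref{kernel}(ii) at $p_k^\flat$. The relevant loops are nondegenerate, so by \eqref{sizes} their lengths and amplitudes differ from those of $\Omega$ by $O(k^{-12})$. The first bound in \eqref{sizes} completes the proof.
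\end{proof}

\section{The inverse spectral problem}\label{s5}

\subsection{Correlations of the wave trace}

For $t,\alpha>0$, define the spectral sum
\[
V(t,\alpha,k)=\frac{\sqrt{\pi/2}\,k^{\frac m2-\frac{11}6}}{\ii t\alpha^{5/2}}\sum_j\hat g\Big(\frac{k_j-\alpha k}{\alpha k^{2/3}}\Big)e^{-\ii tk_j},
\]
and put $V(t,-\alpha,k)=\overline{V(t,\alpha,k)}$. The data that we use are the averages
\[
\mathcal C(t_1,\alpha_1;t_2,\alpha_2)=\big\langle V(t_1,\alpha_1,\cdot)\overline{V(t_2,\alpha_2,\cdot)}\big\rangle .
\]

\begin{proposition}\label{corr}
Let $\Omega\in\G_{m,\tau}$ and let $t_1,t_2$ be regular. Then $\mathcal C(t_1,\alpha_1;t_2,\alpha_2)$ exists. It vanishes unless there are loops $\gamma,\gamma'$ of lengths $t_1,t_2$ with a common base point and with $\alpha_1L_{\gamma}'=\alpha_2L_{\gamma'}'$. If $\theta\in\Theta$, $q\ge q_0$, $r>3q$, and $L_q(\theta),L_r(\theta)$ are regular, then for every $\xi\ne0$
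\begin{equation}\label{key}
\Big|\mathcal C\Big(L_q(\theta),\frac\xi{L_q'(\theta)};L_r(\theta),\frac\xi{L_r'(\theta)}\Big)\Big|=4\tau^2|\xi|^{-m-1}a_q(\theta)a_r(\theta).
\end{equation}
\end{proposition}

\begin{proof}
Let $t$ be regular and $\alpha>0$. Denote by $\theta_\gamma$ the base point of $\gamma$. We claim that
\begin{equation}\label{VZ}
V(t,\alpha,k)=\sum_{|\gamma|=t}c_\gamma a_\gamma Z\big(\theta_\gamma,\alpha L_\gamma'(\theta_\gamma),k\big)+o(1).
\end{equation}
Choose $\chi$ equal to $1$ near $t$, with support so small that all loops with lengths in $\supp\chi$ lie on short branches through the loops of length $t$. Put $w=\alpha k^{2/3}$. Since $g$ is a Schwartz function, the sum over $j$ in $V$ equals
\[
\frac1{2\pi}\int\hat g(\lambda/w)\,e^{-\ii(\alpha k+\lambda)t}\sum_j\hat\chi(k_j-\alpha k-\lambda)\,d\lambda+O(k^{-\infty}).
\]
Insert Theorem \ref{born}, with $k$ replaced by $\alpha k$. Its error contributes $O(k^{-\frac23+\frac58+\frac1{50}})=o(1)$ to $V$. If $(\alpha k+\lambda)^{3/2}$ is replaced by $(\alpha k)^{3/2}$, the main term contributes
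\[
\frac{k^{\frac m2+\frac13}}t\sum_\gamma c_\gamma\int a_\gamma L_\gamma\chi(L_\gamma)\,g\big(w(L_\gamma-t)\big)e^{\ii\alpha k(L_\gamma-t)}p^\sharp_{\alpha k}\,d\theta .
\]
The integrand is concentrated where $|\theta-\theta_\gamma|\lesssim k^{-2/3}$. We freeze the amplitude at $\theta_\gamma$ and linearize $L_\gamma$. These changes and the replacement just made each alter the integrand by a relative amount $O(k^{-1/3})$, with Schwartz tails. By \eqref{sizes}, their total cost is
\[
O\big(k^{\frac m2+\frac13}\,k^{-\frac13}\,k^{-\frac23}\,k^{\frac1{50}-\mu}\big)=O\big(k^{-\frac16+\frac1{50}}\big).
\]
The resulting integral only involves Fourier modes of size comparable to $k$, on which $p^\sharp_{\alpha k}$ agrees with $p$. This proves \eqref{VZ}. For $\alpha<0$, it holds with $\overline{c_\gamma}$ in place of $c_\gamma$.

The first two assertions now follow from (G2) and the Cauchy--Schwarz inequality. In \eqref{key}, condition (G4) leaves only $\gamma_q(\theta)$, $\gamma_r(\theta)$ and their reversals, which give four equal terms.
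\end{proof}

\subsection{Matching the loops of two domains}

Let $\Omega,\tilde\Omega$ be as in Theorem \ref{main}(ii), and mark the objects attached to $\tilde\Omega$ with a tilde. The heat trace of a Lipschitz domain is $|\Omega|/(4\pi t)-\ell/(8\sqrt{\pi t})+o(t^{-1/2})$ \cite{Br}. The two heat traces differ by $O(1)$, so $\ell=\tilde\ell$. By Weyl's law, the two sums $V$, both formed with the exponent $m$, differ by $o(1)$. The two domains therefore have the same correlations $\mathcal C$.

\begin{lemma}\label{match}
There are constants $c_0>0$ and $c_*$, and countably many $C^3$ maps $M_i$ from open arcs to $\T$, such that for almost every $\theta$ some $i$ satisfies
\[
|M_i'(\theta)|=c_0,\qquad\beta(\theta)=\tilde\beta(M_i(\theta))+c_* .
\]
\end{lemma}

\begin{proof}
Take $t_*$ for which \eqref{window} holds for both domains. Fix $q\ge\max(q_0,\tilde q_0)$ with $L_r>t_*$ for all $r\ge q$. The loops of $\tilde\Omega$ with lengths in $(t_*,\ell)$ lie on countably many branches. So the lengths of those based outside $\tilde\Theta$ form a null set. By (G4), $L_r'\ne0$ almost everywhere, so preimages of null sets under $L_r$ are null. Hence almost every $\theta$ has the following properties:
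\begin{itemize}
\item $\theta\in\Theta$;
\item each $L_r(\theta)$, $r\ge q$, is regular for both domains;
\item every loop of $\tilde\Omega$ of length $L_q(\theta)$ is based in $\tilde\Theta$.
\end{itemize}
Fix such a $\theta$ and put $\alpha_r=1/L_r'(\theta)$.

By \eqref{key}, $\mathcal C(L_q(\theta),\alpha_q;L_r(\theta),\alpha_r)\ne0$ for $r>3q$. If $\tilde m>m$, then Proposition \ref{corr} for $\tilde\Omega$ would make this average vanish. Thus $\tilde m=m$. The same proposition provides loops $\gamma,\gamma'$ of $\tilde\Omega$ with a common base point $\tilde\theta$ such that
\begin{equation}\label{pair}
|\gamma|=L_q(\theta),\qquad|\gamma'|=L_r(\theta),\qquad\alpha_q\tilde L_\gamma'(\tilde\theta)=\alpha_r\tilde L_{\gamma'}'(\tilde\theta)=:\xi .
\end{equation}

There are finitely many choices of $\gamma$. By \eqref{window} and compactness, each of their base points carries only finitely many loops with fewer than $\tilde q_0$ links and length in $[L_q(\theta),\ell]$. So for all large $r$ we may take $\gamma'=\tilde\gamma_{\tilde r}(\tilde\theta)$ for some integer $\tilde r$. Lemma \ref{loops}(ii) gives
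\[
\tilde r=(\tilde I/I)^{3/2}r+O(1/r).
\]
Comparing consecutive values of $r$ shows that $(\tilde I/I)^{3/2}$ is an integer. The argument can now be repeated with the domains exchanged, so its reciprocal is an integer too. Hence $I=\tilde I$, and $\tilde r=r$ for large $r$.

One loop $\gamma$ occurs for all $r$ in an infinite set $\mathcal R$. This fixes $\tilde\theta\in\tilde\Theta$ and $\xi$. For large $r,r'\in\mathcal R$ with $r'>3r$, evaluate $\mathcal C(L_r(\theta),\alpha_r;L_{r'}(\theta),\alpha_{r'})$ by \eqref{key} in both domains. In view of \eqref{pair},
\[
\tau^2a_r(\theta)a_{r'}(\theta)=\tilde\tau^2|\xi|^{-m-1}\tilde a_r(\tilde\theta)\tilde a_{r'}(\tilde\theta).
\]
By Lemma \ref{loops}(iii), $a_r(\theta)/\tilde a_r(\tilde\theta)\to1$. Letting $r'\to\infty$ and then $r\to\infty$, we find
\[
|\xi|^{-1}=c_0:=(\tau/\tilde\tau)^{2/(m+1)},\qquad a_r(\theta)=\tilde a_r(\tilde\theta)\quad\text{for large }r\in\mathcal R .
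\]
The second identity implies that, along $\mathcal R$,
\[
r^2\big(A_r/\tilde A_r-1\big)\longrightarrow\tfrac14I^2\big(\tilde\beta(\tilde\theta)-\beta(\theta)\big).
\]
Since $A_r/\tilde A_r$ is a $C^2$ function of $1/r$, a finite limit along one subsequence is the limit of the whole sequence. So $\beta(\theta)-\tilde\beta(\tilde\theta)$ is a constant $c_*$ independent of $\theta$.

Finally, $\tilde\theta=M(\theta)$ for the local diffeomorphism $M=\tilde L_\gamma^{-1}\circ L_q$, and $M'(\theta)=1/\xi$ by \eqref{pair}. Countably many such maps suffice.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

Part (i) was proved in Section \ref{s3}. For part (ii), recall that if a $C^1$ function vanishes on a measurable set, then its derivative vanishes almost everywhere on that set. Apply this repeatedly on the sets where $M_i'=\pm c_0$ and $\beta=\tilde\beta\circ M_i+c_*$. Almost everywhere on them, $M_i''=M_i'''=0$ and $\mathcal J=D_{\pm c_0}\tilde{\mathcal J}\circ M_i$. By Lemma \ref{match} and continuity,
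\[
\mathcal J(\T)\subset D_{c_0}\tilde{\mathcal J}(\T)\cup D_{-c_0}\tilde{\mathcal J}(\T).
\]
The two compact sets on the right are disjoint by (G5), and reflecting $\tilde\Omega$ exchanges them. Since $\mathcal J(\T)$ is connected, we may assume that it lies in the first.

By (G5), $\tilde{\mathcal J}$ is an embedding and $\mathcal J$ is injective. Hence $\mathcal J=D_{c_0}\tilde{\mathcal J}\circ M$ for an injective $C^1$ map $M:\T\to\T$. Differentiate the first two components and compare with the last two. This gives
\[
(M'-c_0)\,(\tilde\beta'',\tilde\beta''')\circ M=0,
\]
so $M'=c_0$. An injective map of the circle with constant positive derivative is a rotation, and therefore $c_0=1$. After rotating $\tilde\Omega$, we have $\beta'=\tilde\beta'$.

By \eqref{beta}, the function $\rho^{-2/3}-\tilde\rho^{-2/3}$ is then a linear combination of $1$, $\cos\theta$ and $\sin\theta$. The function $\rho-\tilde\rho$ is orthogonal to all three, because the perimeters agree and both curves are closed. Consequently
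\[
\int_\T(\rho-\tilde\rho)\big(\rho^{-2/3}-\tilde\rho^{-2/3}\big)d\theta=0 .
\]
The integrand is negative wherever $\rho\ne\tilde\rho$. Thus $\rho=\tilde\rho$, and the domains differ by a translation.

For the last assertion, choose an increasing sequence of $C^2$-compact subsets of $\G_{m,\tau}$ whose union has full measure. On the isometry classes of each, the spectrum is a continuous injection of a compact space, so its inverse is continuous. These inverses combine to a Borel map. \qed

\section{Conclusion}\label{s6}

We have shown that a strictly convex drum with a Gaussian support function of high finite smoothness is almost surely a function of its Dirichlet spectrum. The information comes from the part of the wave trace that would be smooth for a smooth drum, and no single periodic orbit has to be identified.

The proof uses (G2) for both domains, and it remains open whether a sample is determined among all convex domains. It would also be of interest to lower the order $m$, to let the strength $\tau$ vary along the boundary, and to treat nonconvex domains.

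\appendix

\section{The glancing region}\label{appA}

In both appendices we work on $\Omega_k$, with arc length $s\in\R/\ell\mathbb Z$ and $h=1/k$. Only \eqref{adm} is used, so we may take $k'=k$. We write $b\in S_\delta$ if $|\partial^\alpha b|\le C_\alpha k^{\delta|\alpha|}$ for all $\alpha$. The curvature and its first ten derivatives belong to $S_\delta$. For semiclassical operators with such coefficients, each term of the symbolic calculus gains $h^{1-\delta}$, and the sharp G\aa rding inequality holds with error $O(h^{1-\delta})$ \cite[Section 18.5 and Theorem 18.6.7]{H}.

\begin{lemma}\label{glance}
Let $\chi\in C_0^\infty(0,\ell)$ and let $\eta>0$ be small. If $a\in C_0^\infty(-1,1)$ equals $1$ on $[-1+\eta,1-\eta]$, then, uniformly in $s_0$,
\[
\sum_j\hat\chi(k_j-k)k_j^{-1}\psi_j(s_0)\big[(1-a(hD_s))\psi_j\big](s_0)=O(k^{-\infty}).
\]
\end{lemma}

\begin{proof}
By a partition of unity we may assume $\supp\chi\subset(t_0-d,t_0+d)$, with $d$ small compared with $t_0$ and $\ell-t_0$. In a collar of the boundary, let $y$ be the distance to the boundary and $J=1-y/\rho$. Conjugation by $J^{1/2}$ turns $-h^2\Delta$ into
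\[
P=(hD_y)^2+hD_sJ^{-2}hD_s+h^2W,\qquad W\in S_\delta\ \text{real}.
\]
For any Fourier transform $f(\lambda)$ of a function in $C_0^\infty(-d,d)$, set
\[
v_f(t)=J^{1/2}\sum_jf(k_j-k)e^{-\ii t(k_j-k)}k_j^{-1}\psi_j(s_0)e_j .
\]
The class of such $f$ is closed under multiplication by $\lambda$. The $v_f$ are polynomially bounded in $H^4$, and
\begin{equation}\label{eqs}
(P-1)v_f=2hv_{\lambda f}+h^2v_{\lambda^2f},\qquad\ii\partial_tv_f=\frac{P-1}{2h}v_f-\frac h2v_{\lambda^2f}.
\end{equation}
Up to $O(h^\infty)$, $v_f(0)$ is an average over $|t|<d$ of the normal derivative at $x(s_0)$ of the kernel of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$. By finite propagation speed, it is $O(h^\infty)$ at distance greater than $d$ from $x(s_0)$.

We use tangential operators $B=b(t,y,s,hD_s)$ supported in the collar. They preserve the Dirichlet condition. Denote by $\sigma$ the variable dual to $s$, and let $\mathcal E=\{|\sigma|>J\}$. Here $J$ is computed for $\Omega$, which is harmless by \eqref{adm}.

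\emph{The elliptic region.} Let $b$ have order zero and be supported in $\{|\sigma|\ge J+c\}$ for some $c>0$. There $P-1$ is coercive. Apply $B$ to the first equation in \eqref{eqs} and test against $Bv_f$. This gives
\[
\|Bv_f\|_{H^1_h}\lesssim h^{1-\delta}\sum_{f'\in\{f,\lambda f,\lambda^2f\}}\|B'v_{f'}\|_{H^1_h}+O(h^\infty),
\]
where $B'$ is of the same kind with slightly larger support. Iteration yields $Bv_f=O(h^\infty)$ in the semiclassical Sobolev space $H^1_h$, uniformly in $t$.

\emph{The region $\sigma\approx1$.} For $0\le t\le t_0$ and $1\le c\le2$, put $t'=t_0-t$ and
\[
\phi_0=c\eta e^{C_0t'}-(1-\sigma),\qquad\phi_\pm=cd(1+t')\mp(s-s_0+t').
\]
The relevant vector field is
\[
\mathcal D=\partial_t+\sigma J^{-2}\partial_s-\tfrac12\sigma^2(\partial_sJ^{-2})\partial_\sigma,
\]
and $\partial_sJ^{-2}=O(y)$. On $\{\phi_0\ge0\}\setminus\mathcal E$ we have $y/\rho\le1-\sigma\le c\eta e^{C_0t'}$. Choose $C_0$ large and then $\eta$ small. On that set,
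\[
\mathcal D\phi_0=-C_0c\eta e^{C_0t'}+O(y)<0,\qquad\mathcal D\phi_\pm=-cd+O(\eta e^{C_0\ell})<0 .
\]

Let $E(x)=e^{-1/x}$ for $x>0$ and $E(x)=0$ otherwise. Define
\[
b_c=b_*(y,\sigma)E(\phi_0)E(\phi_+)E(\phi_-),
\]
where $b_*\ge0$ has compact support and equals $1$ near all the sets $\{\phi_0\ge0\}\setminus\mathcal E$. Then $b_c\mathcal Db_c$ is the sum of a nonpositive symbol and a symbol supported in $\mathcal E$. The $y$-derivatives of $b_c$ are also supported in $\mathcal E$. At $t=0$, the support of $b_c$ lies near the boundary point $s_0-t_0$, so $B_cv_f(0)=O(h^\infty)$.

Suppose that $\|B_cv_f(t)\|=O(h^N)$ for all $c<2$ and all $f$, uniformly in $t$. This is true for some negative $N$. By \eqref{eqs},
\[
\frac d{dt}\|B_cv_f\|^2=2\Re\Big\langle\Big(\partial_tB_c+\frac\ii{2h}[P,B_c]\Big)v_f,B_cv_f\Big\rangle+O(h^{2N+1}).
\]
For $c<c'<2$, the symbol $b_{c'}$ is positive on $\supp b_c\setminus\mathcal E$. So the elliptic estimate and the sharp G\aa rding inequality bound the right side from above by $Ch^{2N+1-\delta}$. Thus $N$ improves by $(1-\delta)/2$, and $B_cv_f=O(h^\infty)$. The region $\sigma\approx-1$ is treated in the same way.

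It follows that $(1-a(hD_s))v_f(t_0)=O(h^\infty)$ in $L^2$ near $x(s_0)$. Interpolation with the $H^4$ bound gives the same estimate in $H^3$, and hence for the normal derivative at $x(s_0)$. The choice $f(\lambda)=e^{\ii t_0\lambda}\hat\chi(\lambda)$ proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{kernel}}\label{appB}

\emph{Step 1: the boundary integral equation.} Let $\Lambda(\zeta)$ be the Dirichlet-to-Neumann map of $\Delta+\zeta^2$. On $\Im\zeta\ge1$ it is holomorphic and polynomially bounded from $H^2$ to $H^1$. Its polar parts are $\psi_j\otimes\psi_j/(\zeta^2-k_j^2)$.

Take a real even $a$ as in Lemma \ref{glance}, supported in $|\sigma|\le1-\eta/2$. Let $f_s$ be $a(hD)$ applied to the Dirac mass at $s$. Since $\chi$ is supported in $t>0$, the function $\hat\chi$ decays in the lower half plane. Moving the contour downward and using Lemma \ref{glance}, we get
\begin{equation}\label{contour}
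K_\chi(s)=\frac\ii{2\pi}\int_{\R+\ii}\hat\chi(\zeta-k)\,(\Lambda(\zeta)f_s)(s)\,d\zeta+O(k^{-\infty}).
\end{equation}
Here the pole expansion is made convergent by subtracting a polynomial in $\zeta$, which integrates to zero. The poles $-k_j$ contribute $O(k^{-\infty})$.

Let $G=\frac\ii4H_0^{(1)}(\zeta|x-x'|)$. Let $S$ and $N$ be the boundary operators with kernels $G$ and $2\partial_{\nu'}G$, and let $T$ be the normal derivative of the double layer potential. The jump relations and Maue's formula \cite{Kr} read
\begin{equation}\label{jump}
\Lambda=-2T+\Lambda N,\qquad T=\partial_sS\partial_s+\zeta^2\nu\cdot S\nu .
\end{equation}
Consider a chord of length $l$ leaving $x'$ at angle $\varphi'$ and reaching $x$ at angle $\varphi$. The kernel of $N$ is $-\frac{\ii\zeta}2H_1^{(1)}(\zeta l)\sin\varphi'$. For $l$ bounded below, the Hankel asymptotics give, with relative errors $O(k^{-1})$,
\begin{equation}\label{far}
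N(x,x')\sim e^{3\pi\ii/4}\Big(\frac\zeta{2\pi l}\Big)^{1/2}e^{\ii\zeta l}\sin\varphi',\qquad-2T(x,x')\sim-\ii\zeta\sin\varphi\,N(x,x').
\end{equation}

\emph{Step 2: expansion in words.} The estimate \eqref{Y} is uniform in $k$. Hence a trajectory with $\cos\varphi_0\in\supp a$ satisfies $\sin\varphi_i\gtrsim\sqrt\eta$ during its first $1/\eta$ reflections. In particular, $|\cos\varphi_i|<\sigma_1:=1-c\eta$ there. Let $d$ be a small multiple of $\sqrt\eta$ such that these links are longer than $2d$ and
\[
\big|\partial_{s'}|x(s)-x(s')|\big|\ge\frac{1+\sigma_1}2\qquad\text{for }0<|s-s'|\le d .
\]
For small $\eta$, the integer $Q=\lceil6\ell/d\rceil$ is less than $1/\eta$. Moreover, every loop with length near $\supp\chi$ has $a(\cos\varphi_0)=1$ and fewer than $Q$ links.

Fix a small $\varepsilon<(1-\delta)/10$. Split $N=N_0+N_*+N_1$, where $N_0$ and $N_1$ carry the cutoffs $\vartheta(k^{1-\varepsilon}(s-s'))$ and $1-\vartheta((s-s')/d)$. Split $S$, and hence $T$, in the same way.

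Iterate \eqref{jump}, which adds letters on the left of a word in $N_0,N_*,N_1$. Stop as soon as the word contains $Q$ letters $N_1$, or $M$ letters $N_0$, or one letter $N_*$, where $M$ is arbitrarily large. Then $\Lambda f_s$ is the finite sum of the terms $-2T\mathsf wf_s$ over the unstopped words $\mathsf w$ and the terms $\Lambda\mathsf wf_s$ over the stopped words.

If $\mathsf w$ contains $Q$ letters $N_1$, then $|\Lambda\mathsf wf_s|\le C_k|\zeta|^Ce^{-2\ell\Im\zeta}$ for $\Im\zeta\ge1$. Since $\hat\chi$ grows at most like $e^{\ell\Im\zeta}$, moving the contour upward shows that this term contributes exactly zero to \eqref{contour}. In the other terms we may restrict to $|\Re\zeta-k|\le k^\varepsilon$.

\emph{Step 3: the form of the terms.} Let $\mathcal S$ denote the amplitudes that are holomorphic for $|\Re\zeta-k|\le k^\varepsilon$, $0\le\Im\zeta\le1$, and satisfy there
\[
|\partial^\alpha\partial_\zeta^jb|\lesssim k^{(\delta+\varepsilon)|\alpha|-(1-\varepsilon)j}.
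\]
Suppose that $\mathsf w$ consists of $n\le Q$ letters $N_1$ and $i$ letters $N_0$. We claim that, up to $O(k^{-\infty})$,
\begin{equation}\label{form}
\mathsf wf_s(s_n)=\int e^{\ii k(s_0-s)\sigma+\ii\zeta\Phi(s_0,\dots,s_n)}\,b\;d\sigma\,ds_0\cdots ds_{n-1},\qquad b\in k^{1+\frac n2-i(1-2\varepsilon)}\mathcal S .
\end{equation}
The amplitude is supported near the stationary set of the phase. That set consists of the billiard paths with $s_0=s$ and $\cos\varphi_0=\sigma\in\supp a$. In particular, the $s_n$-derivative of the phase has modulus at most $\sigma_1k$ on $\supp b$.

For the empty word, take $b=\frac k{2\pi}a(\sigma)\vartheta((s_0-s)/d)$. A letter $N_1$ adds a link, by \eqref{far}. We may then cut off to a neighborhood of the stationary set, since each integration by parts away from it gains $k^{\delta+\varepsilon-1}$.

A letter $N_0$ keeps the phase, which we call $\Psi$. It replaces $b$ by
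\[
\int N_0(s_n,s_n-w)\,e^{\ii[\Psi(s_n-w)-\Psi(s_n)]}\,b(s_n-w)\,dw .
\]
Here $|w|\le k^{\varepsilon-1}$ and $|N_0|\lesssim(1+k|w|)^{1/2}$. At fixed $w$, each spatial derivative costs at most $k^{\delta+\varepsilon}$, and each $\zeta$-derivative gains $k^{\varepsilon-1}$. So $N_0$ gains a factor $k^{2\varepsilon-1}$, and the claim follows.

The operators $N_*$ and $S_*$ map \eqref{form} to $O(k^{-\infty})$. Indeed, the total phase has $s_n$-derivative at least $(1-\sigma_1)k/3$ in modulus, while each derivative of the amplitude costs at most $k^{1-\varepsilon}$. The words with $M$ letters $N_0$ contribute $O(k^{C-M/2})$, with $C$ independent of $M$. All stopped words are therefore negligible.

It remains to apply $T_1$ and $T_0$. The operator $T_1$ adds a link, by \eqref{far}. The operator $S_0$ keeps the phase, as $N_0$ does. To find its effect on the amplitude, expand $\Psi$ and $b$ in $w$, and use the formula
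\[
\int\frac\ii4H^{(1)}_0(k|w|)\,\vartheta(k^{1-\varepsilon}w)\,e^{-\ii k\sigma'w}dw=\frac{\ii}{2k\sqrt{1-\sigma'^2}}+O(k^{-\infty}),\qquad|\sigma'|\le\sigma_1 .
\]
For $n\ge1$ we have $\partial_{s_n}\Phi=\cos\varphi_n$. Hence \eqref{jump} shows that $-2T_0$ multiplies $b$ by $-\ii k\sin\varphi_n$, with relative error in $k^{\delta-1+3\varepsilon}\mathcal S$.

\emph{Step 4: conclusion.} Set $s_n=s$. Expand each amplitude in $\zeta-k$ to high order, and use
\[
\int_{\R+\ii}\hat\chi(\zeta-k)(\zeta-k)^je^{\ii\zeta\Phi}d\zeta=2\pi(-\ii)^j\chi^{(j)}(\Phi)e^{\ii k\Phi}.
\]
The terms with $n=0$ disappear, because then $\Phi=0$. Up to an arbitrary power of $1/k$, we obtain
\begin{equation}\label{final}
K_\chi(s)=\sum_{n=1}^Q\int e^{\ii k[(s_0-s)\sigma+\Phi(s_0,\dots,s_{n-1},s)]}\,b_n\,d\sigma\,ds_0\cdots ds_{n-1}.
\end{equation}
Here $b_n\in k^{2+\frac n2+\varepsilon}S_{\delta+\varepsilon}$. It is supported where $\Phi\in\supp\chi$ and consecutive points are separated.

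To prove (i), multiply \eqref{final} by $p_k\in S_\delta$ and integrate in $s$. A stationary point in all the variables would be a periodic orbit with length in $\supp\chi$. There is none for $\Omega$. By \eqref{adm} and compactness, the gradient of the phase is bounded below on $\supp b_n$ for large $k$. Integration by parts gives $O(k^{-\infty})$.

For (ii), the stationary points of \eqref{final} at fixed $s$ are the loops based at $s$. They are uniformly nondegenerate. The Hessian has determinant $-\det\mathcal H$ and the same signature as $\mathcal H$. The leading amplitude comes from the two terms $T_0N_1^n$ and $T_1N_1^{n-1}$, which contribute equally by \eqref{far} and Step 3. At a loop it equals
\[
\frac k{2\pi}\cdot2k\,\chi(\Phi)\,e^{3\pi\ii n/4}\Big(\frac k{2\pi}\Big)^{n/2}\frac{\prod_{i=0}^n\sin\varphi_i}{(l_0\cdots l_{n-1})^{1/2}},
\]
with an error $O(k^{2+\frac n2}k^{\delta-1+3\varepsilon})$.

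The Morse lemma reduces the phase to a quadratic form by a change of variables whose derivatives lie in $S_\delta$. In the stationary phase expansion for a quadratic form, each further term then gains $k^{2(\delta+\varepsilon)-1}$, and so does the bound for the remainder. For $\delta=1/20$ and small $\varepsilon$, all errors are smaller than the leading order by $k^{-7/8}$. The leading term is the amplitude above multiplied by
\[
(2\pi/k)^{(n+1)/2}\,|\det\mathcal H|^{-1/2}\,e^{\ii\pi\operatorname{sgn}\mathcal H/4}\,e^{\ii kL_\gamma}.
\]
By \eqref{amp}, this is the term displayed in (ii). \qed

\end{document}
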